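\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}

\title{A roughening transition for two-dimensional integer-valued surfaces with general interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

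\begin{document}
\maketitle

\begin{abstract}
We consider integer-valued random surfaces on the two-dimensional torus with an arbitrary even nearest-neighbour weight $w$. We prove that the surface is logarithmically rough whenever $w$ varies slowly in an explicit $\ell^2$ sense. No convexity, monotonicity or curvature bound is imposed on $-\log w$, and $w$ may vanish. In particular, let $W$ be any nontrivial even profile that is continuous almost everywhere and has a bounded, square-integrable, decreasing envelope. For large $M$, the surface with weight $W(k/M)$ has variance at least $cM^2\log r$ at distance $r$. As a consequence, every even potential that is asymptotic to a power of $|k|$ and has a strict minimum at $0$ undergoes a roughening transition. The proof is a Mermin--Wagner argument carried out on the surface itself, without duality.
\end{abstract}

\section{Introduction}

Integer-valued random surfaces are the standard effective models for an interface between two phases. In two dimensions they are expected to undergo a {\bf roughening transition}: the surface is flat at low temperature, while at high temperature the variance of a height difference grows like the logarithm of the distance. Flatness follows from a Peierls argument \cite{BW82}. Roughness was first proved by Fr\"ohlich and Spencer \cite{FS81} for the potentials $k^2$ and $|k|$, through a multiscale analysis of the dual Coulomb gas. For the potential $k^2$, the scaling limit at high temperature was later identified in \cite{BPR24}.

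A different approach, based on planar percolation and on \cite{She05}, was found by Lammers \cite{Lam22}, who treated convex potentials on planar graphs of degree three. It was brought to the square lattice in \cite{AHPS21,EL23,LO24} and made quantitative in \cite{Lam22b}, for convex potentials with additional structure, such as non-increasing second differences. Beyond convexity, Ott and Schweiger \cite{OS25} proved roughness for $|k|^p$ with $0<p\le2$. Dario, van Engelenburg and Garban \cite{DEG26} then covered weights that are mixtures of centred Gaussians. Some particular models with steps of size at most one are also known to be rough, see for example \cite{CPST21,GM21}.

Each of these proofs depends on the form of the interaction. On the square lattice, the general classes above consist of potentials that increase with $|k|$ and grow at most quadratically. For real-valued surfaces much less is needed: arguments of Mermin--Wagner type apply to non-convex potentials, to certain non-smooth ones, and to hard cores \cite{BLL75,ISV02,MP15}. It is therefore natural to ask whether roughness survives, whatever the interaction, when the heights are restricted to a sufficiently fine lattice. The problem of general integer-valued potentials is raised in \cite{KP17}; see also \cite[Section 1.3]{Vel06}. In this paper we give a positive answer for even nearest-neighbour interactions.

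\subsection{Slowly varying potentials: a warm-up}

Our first result concerns the box $\Lambda_n=[-n,n]^2\cap\Z^2$ with centre $o$. The models are defined in Section~\ref{sec:prelim}.

\begin{thm}\label{thm:box}
There are absolute constants $\beta_0,c,n_0>0$ with the following property. Let $0<\beta\le\beta_0$ and $n\ge n_0$. Suppose that each edge $e$ carries a summable weight $w_e=\exp(-V_e)$ with $|V_e(k+1)-V_e(k)|\le\beta$ for all $k\in\Z$. Then for every boundary condition on $\partial\Lambda_n$,
$$\Var(\varphi_o)\ge c\beta^{-2}\log n .$$
\end{thm}

This assumption rules out fast growth, jumps and hard cores. However, the proof only needs the weight to be nearly constant around the gradients that actually occur, apart from a sparse set of edges. This leads to the general result.

\subsection{Main results}

Let $w:\Z\to[0,\infty)$ be even, square-summable and not identically zero. Write $\|\cdot\|$ for the norm of $\ell^2(\Z)$. For an integer $m\ge1$, set
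\begin{equation}\label{eq:theta}
w^{(m)}(k)=\min_{|l-k|\le m}w(l),\qquad
\Gamma(w)=\sup_{I}\,|I|\min_{k\in I}w(k)^2,\qquad
\theta_m(w)=\frac{\|w-w^{(m)}\|\,\|w\|^3}{\Gamma(w)^2},
\end{equation}
where $I$ ranges over the finite intervals of $\Z$. Multiplying $w$ by a constant does not change $\theta_m(w)$. Let $\varphi$ be the surface with weight $w$ on the torus $\T_N=(\Z/2N\Z)^2$.

\begin{thm}\label{thm:main}
There are absolute constants $\delta_0,m_0,r_0,c,C>0$ with the following property. Suppose that $\theta_m(w)\le\delta_0$ for some $m\ge m_0$. Then for all $N\ge N_0(w)$, all $x,y\in\T_N$ at distance $r\ge r_0$ and all finite $H\subset\Z$,
\begin{equation}\label{eq:main}
\P(\varphi_x-\varphi_y\in H)\le\frac{C|H|}{m\sqrt{\log r}}+Cr^{-2/3}
\qquad\text{and}\qquad
\Var(\varphi_x-\varphi_y)\ge c\,m^2\log r .
\end{equation}
\end{thm}

We call $W:\R\to[0,\infty)$ a {\bf profile} if it is even, continuous at almost every point and not almost everywhere zero, and if $W(t)\le W^*(|t|)$ for some bounded non-increasing $W^*\in L^2([0,\infty))$.

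\begin{cor}\label{cor:profile}
For every profile $W$ there are $M_0,c>0$ such that the following holds for $M\ge M_0$. The surface with weight $w(k)=W(k/M)$ satisfies
$$\Var(\varphi_x-\varphi_y)\ge cM^2\log r$$
for all $N\ge N_0(w)$ and all $x,y\in\T_N$ at distance $r\ge r_0$.
\end{cor}

Examples include the double well $W(t)=\exp(-\lambda(t^2-1)^2)$ for any $\lambda>0$, potentials that are discontinuous or oscillate, and the indicator of any symmetric finite union of bounded intervals. The last class contains uniform $M$-Lipschitz functions, as well as surfaces whose steps must satisfy $M\le|k|\le2M$.

\begin{cor}\label{cor:transition}
Let $U:\Z\to\R$ be even, and suppose that $U(k)/|k|^p$ converges to a limit in $(0,\infty)$ as $|k|\to\infty$, for some $p>0$. Consider the weight $w=\exp(-\beta U)$.
\begin{enumerate}[(i)]
\item If $\beta$ is small enough, then $\Var(\varphi_x-\varphi_y)\ge c(U)\beta^{-2/p}\log r$ for all $N\ge N_0(w)$ and all $x,y$ at distance $r\ge r_0$.
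\item If $U(k)>U(0)$ for all $k\ne0$, then $\sup_{N,x,y}\P(\varphi_x\ne\varphi_y)\to0$ as $\beta\to\infty$.
\end{enumerate}
\end{cor}

Part (ii) is a routine Peierls estimate, included to exhibit the transition.

\begin{rmk}
The order $M^2\log r$ cannot be improved in general. For Gaussian $W$ it is also an upper bound, by comparison with the real-valued free field. For general $W$ we prove lower bounds only, and we do not address the scaling limit. The torus and the evenness of $w$ enter the proof of Theorem~\ref{thm:main} only through Lemma~\ref{lem:peierls}.
\end{rmk}

The proof first adds noise to $\varphi$. This produces a real-valued surface that feels the lattice $\Z$ only at a sparse set of defects. An isolated group of defects can be moved by integer amounts at little cost, using a smooth cutoff function. A random test, which succeeds with high probability, turns this into an exact invariance under real shifts of the group. Different tests use disjoint sets of edges, so their costs do not accumulate over the scales.

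Several ingredients come from earlier work. The removal of defects scale by scale plays the role of the neutralization of charges in \cite{FS81}. Splitting an interaction into a smooth part and a sparse remainder is the idea of Ioffe, Shlosman and Velenik \cite{ISV02}, and the use of two opposite shifts goes back to Pfister \cite{Pfi81}. For real-valued surfaces with hard cores, Mi\l o\'s and Peled \cite{MP15}, building on Richthammer \cite{Ric07}, controlled exceptional edges by the chessboard estimate, and we do the same. The decomposition of a sparse set into islands is of the kind used by G\'acs \cite{Gac01} and in \cite{DRS12}.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} defines the models and records two facts about the torus. Section~\ref{sec:local} proves a local criterion for roughness, Proposition~\ref{prop:local}, and deduces Theorem~\ref{thm:box}. In Section~\ref{sec:rough} we verify this criterion on the torus, which gives Theorem~\ref{thm:main}, Corollary~\ref{cor:profile} and Corollary~\ref{cor:transition}(i). Section~\ref{sec:flat} treats low temperatures. A deterministic estimate on distances is proved in Appendix~\ref{app:metric}.

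\section{Preliminaries and notation}\label{sec:prelim}

\subsection{Notation}

The letters $c,C$ denote positive constants, which are absolute unless stated otherwise and may change between occurrences. Distances $|x-y|$ and diameters are taken in the supremum norm. For real $r\ge0$ we write $\Lambda_r(x)=\{y\in\Z^2:|y-x|\le r\}$ and $\Lambda_r=\Lambda_r(o)$. Each nearest-neighbour edge $e=(u,v)$ has a fixed orientation, and $\nabla_ef=f_v-f_u$. We use the convention $\Var(X)=\inf_a\E(X-a)^2\in[0,\infty]$.

\subsection{The model in a box}

Let $E_n$ be the set of edges with at least one endpoint in $\Lambda_n$, and let $\partial\Lambda_n$ be the set of their endpoints outside $\Lambda_n$. Let $w_e:\Z\to[0,\infty)$ for $e\in E_n$. A {\bf surface in $\Lambda_n$ with weights $(w_e)$} is a random function $\varphi:\Lambda_n\cup\partial\Lambda_n\to\Z$ whose conditional law on $\Lambda_n$, given its values on $\partial\Lambda_n$, is proportional to $\prod_{e\in E_n}w_e(\nabla_e\varphi)$. The boundary values may be deterministic or random.

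\subsection{The model on the torus}

For $N\ge2$, the surface on $\T_N$ with even weight $w$ is the random function $\varphi:\T_N\to\Z$ that vanishes at a chosen root and has law
$$\P(\varphi)=\frac1Z\prod_{e\in E(\T_N)}w(\nabla_e\varphi).$$
The law of the height differences does not depend on the root.

\subsection{Basic properties of the model}

\begin{enumerate}[(i)]
\item {\bf An $\ell^2$ bound.} For any functions $f_e:\Z\to[0,\infty)$,
\begin{equation}\label{eq:holder}
\sum_\varphi\prod_{e\in E(\T_N)}f_e(\nabla_e\varphi)\le\prod_{e\in E(\T_N)}\|f_e\|,
\end{equation}
where the sum runs over rooted functions. Indeed, $\T_N$ is $4$-edge-connected, so it has two edge-disjoint spanning trees \cite{NW61,Tut61}. Bound $f_e$ by $\|f_e\|$ on the edges outside these trees, and apply Cauchy--Schwarz to the products over the two trees. Each resulting sum factorizes, since a rooted function is freely parametrized by its gradients on a spanning tree. In particular $Z<\infty$.

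\item {\bf Chessboard estimate.} Let $\zeta:\Z\to[0,1]$ be even, and put $F_P=\max_{e\in P}\zeta(\nabla_e\varphi)$ for each plaquette $P$. Then for every set $\cP$ of plaquettes,
\begin{equation}\label{eq:chess}
\E\prod_{P\in\cP}F_P\le\Big(\E\prod_{\text{all }P}F_P\Big)^{|\cP|/(4N^2)} .
\end{equation}
This is the standard consequence of reflection positivity through lines of sites \cite{FILS78,Bis09}; see \cite[Section 3]{MP15} for random surfaces. To check reflection positivity, place the root on one of the two lines fixed by the reflection and condition on the heights along both lines. The two halves are then independent. Since $w$ is even, their laws are mirror images of each other.
\end{enumerate}

\section{Proof of Theorem~\ref{thm:box}}\label{sec:local}

We prove a more general statement, which is also the main input for Theorem~\ref{thm:main}. Given weights $(w_e)$ and an integer $m$, define
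\begin{equation}\label{eq:zeta}
\zeta_e(k)=1-\frac{w_e^{(m)}(k)}{w_e(k)}\in[0,1],
\end{equation}
with $\zeta_e(k)=0$ when $w_e(k)=0$.

\begin{prop}\label{prop:local}
There are absolute constants $\delta_1,m_0,n_0>0$ with the following property. Let $m\ge m_0$ and $n\ge n_0$. Let $\varphi$ be a surface in $\Lambda_n$ such that
\begin{equation}\label{eq:hyp}
\E\prod_{e\in S}\zeta_e(\nabla_e\varphi)\le\delta_1^{|S|}\qquad\text{for all }S\subset E_n .
\end{equation}
Then for every finite $H\subset\Z$,
\begin{equation}\label{eq:local}
\P(\varphi_o\in H)\le\frac{C|H|}{m\sqrt{\log n}}+5n^{-2/3},
\end{equation}
and $\Var(\varphi_o)\ge c\,m^2\log n$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:box}]
Take $m=\lfloor\delta_1/\beta\rfloor$, which is at least $m_0$ if $\beta_0$ is small. Then $\zeta_e\le1-\exp(-\beta m)\le\delta_1$ everywhere, so Proposition~\ref{prop:local} applies.
\end{proof}

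The rest of this section proves Proposition~\ref{prop:local}. We use the scales
$$L_0=2^{64},\qquad L_{j+1}=L_j^{3/2},\qquad R_j=L_j^{5/4}.$$
Define $\delta_1$ by $4\sqrt{\delta_1}=L_0^{-24}$ and set $n_0=L_0^2$. Let $J$ be the largest index with $L_J\le\sqrt n$, so that $L_J>n^{1/3}$.

\subsection{Obtaining a real-valued surface from noise}

Put $\ell=m/4$, where $m\ge4$. Let $b$ be the probability density proportional to $(1-y^2)^{100}\1_{|y|<1}$. Independently of $\varphi$ and of each other, take uniform variables $\xi_x\in[0,1)$ for $x\in\Lambda_n$, and variables $Y_e$ with density $b$ for all edges $e$ of $\Z^2$. Set $\psi=\varphi+\xi$ on $\Lambda_n$ and $\psi=\varphi$ on $\partial\Lambda_n$, so that $\varphi=\lfloor\psi\rfloor$. For $e\in E_n$ define
$$s_e=\nabla_e\psi-\ell Y_e,\qquad \underline w_e=\min\{w_e(k):k\in\Z,\ |k-s_e|\le\ell+1\}.$$
Since $|s_e-\nabla_e\varphi|\le\ell+1$ and $2\ell+2\le m$, we have
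\begin{equation}\label{eq:sandwich}
w_e^{(m)}(\nabla_e\varphi)\le\underline w_e\le w_e(\nabla_e\varphi).
\end{equation}
Given all these variables, declare each $e\in E_n$ to be {\bf bad}, independently, with probability $1-\underline w_e/w_e(\nabla_e\varphi)$. Let $B$ be the set of bad edges.

We condition on the boundary values, on $(s_e)$ and on $B$. From now on $\psi$ is regarded as a point of $\R^{\Lambda_n}$, and we write
$$y_e(\psi)=(\nabla_e\psi-s_e)/\ell .$$
An edge outside $B$ contributes the factor $b(y_e(\psi))\,\underline w_e$ to the joint density, and $\underline w_e$ depends only on $s_e$. Hence the conditional density of $\psi$ is proportional to
\begin{equation}\label{eq:density}
\prod_{e\in E_n}b(y_e(\psi))\ \prod_{e\in B}\big(w_e(\nabla_e\lfloor\psi\rfloor)-\underline w_e\big)_+ .
\end{equation}
The integer parts now appear only on bad edges.

We need two unconditional estimates. Let $\cB(v)$ be the event that $v$ is an endpoint of a bad edge. By \eqref{eq:hyp} and \eqref{eq:sandwich}, $\P(S\subset B)\le\delta_1^{|S|}$ for all $S\subset E_n$. For $V\subset\Lambda_n$ there are $4^{|V|}$ ways to choose an edge at each vertex of $V$, and each choice contains at least $|V|/2$ distinct edges. Therefore
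\begin{equation}\label{eq:Bbound}
\P\Big(\bigcap_{v\in V}\cB(v)\Big)\le L_0^{-24|V|}.
\end{equation}
Next, for $z\in\Z^2$ and an integer $\rho\ge1$, call the pair $(z,\rho)$ {\bf calm} if
$$\sum_{e\subset\Lambda_{5\rho}(z)}(1-|Y_e|)^{-2}\le K\rho^2 .$$
The sum has at most $C\rho^2$ i.i.d.\ terms, each with a finite moment of order $50$. By the Marcinkiewicz--Zygmund inequality, its central moment of order $50$ is at most $C\rho^{50}$. By Markov's inequality we can fix the absolute constant $K$ so that
\begin{equation}\label{eq:calm}
\P\big((z,\rho)\text{ is not calm}\big)\le\rho^{-50}.
\end{equation}

\subsection{Obtaining real shifts from integer shifts}

Let $g:\Z^2\to\R$ be a nonzero function that vanishes outside $\Lambda_n$. Put
$$E(g)=\{e:\nabla_eg\ne0\},\qquad \omega(\psi)=\prod_{e\in E(g)}b(y_e(\psi)).$$
A probability density $p$ on $\R^{\Lambda_n}$ is {\bf adapted} to $g$ if $p=\omega P$, where $P\ge0$ satisfies $P(\psi+g)=P(\psi)$ for all $\psi$. For $0<\kappa\le1/2$, we call $\psi$ {\bf $\kappa$-regular} for $g$ if $\omega(\psi)>0$ and
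\begin{equation}\label{eq:regular}
\frac1{\ell^2}\sum_{e\in E(g)}\frac{(\nabla_eg)^2}{(1-|y_e(\psi)|)^2}\le\frac{\kappa^2}{1600}.
\end{equation}
Let $G$ be the set of such $\psi$. Finally, define
$$\omega^\flat(\psi)=\int_0^1\min_{|s|\le1}\omega\big(\psi+(t+s)g\big)\,dt .$$
Then
\begin{equation}\label{eq:flat}
\min_{|t|\le2}\omega(\psi+tg)\le\omega^\flat(\psi)\le\omega(\psi),
\qquad
\sum_{k\in\Z}\omega^\flat(\psi+kg)=\int_\R\omega^\flat(\psi+tg)\,dt .
\end{equation}
The identity holds because both sides equal $\int_\R\min_{|s|\le1}\omega(\psi+(t+s)g)\,dt$. Note that $\omega$, $\omega^\flat$ and $\1_G$ depend only on the gradients of $\psi$ on $E(g)$.

\begin{defi}\label{def:test}
The {\bf test along $g$} is the following operation, performed with fresh randomness. With probability $\omega^\flat(\psi)/\omega(\psi)$ it succeeds, and $\psi$ is replaced by $\psi+\tau g$, where $\tau\in\R$ has density proportional to $t\mapsto\omega^\flat(\psi+tg)$. Otherwise it fails and $\psi$ is unchanged. A failure is called regular if $\psi\in G$, and irregular if not.
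\end{defi}

\begin{lem}\label{lem:line}
Suppose that $\psi$ has a density $p=\omega P$ adapted to $g$.
\begin{enumerate}[(i)]
\item If $g_o=1$, then $\P(\lfloor\psi_o\rfloor=i,\ \psi\in G)\le2\kappa$ for every $i\in\Z$.
\item The test along $g$ ends in a regular failure with probability at most $9\kappa$.
\item Conditionally on a success, a regular failure or an irregular failure, the configuration after the test has density proportional to
$$\omega^\flat\bar P,\qquad(\omega-\omega^\flat)\1_GP,\qquad(\omega-\omega^\flat)\1_{G^c}P,$$
respectively, where $\bar P(\psi)=\int_0^1P(\psi+tg)\,dt$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\psi\in G$ and $|t|\le1/\kappa$. Each term in \eqref{eq:regular} is bounded by the whole sum, so $|t\nabla_eg|/\ell\le(1-|y_e(\psi)|)/2$ for $e\in E(g)$. We also have $-(\log b)''(y)\le200(1-|y|)^{-2}$. Together with \eqref{eq:regular}, this gives
$$-\frac{d^2}{dt^2}\log\omega(\psi+tg)\le800\cdot\frac{\kappa^2}{1600}=\frac{\kappa^2}2 .$$
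Let $a=a(\psi)$ be the derivative of $t\mapsto\log\omega(\psi+tg)$ at $0$. Then
\begin{equation}\label{eq:taylor}
\omega(\psi+tg)\ge\omega(\psi)\exp\big(at-\kappa^2t^2/4\big)\qquad(\psi\in G,\ |t|\le1/\kappa).
\end{equation}
Put $u=\lfloor1/\kappa\rfloor\ge1/(2\kappa)$. Since $P$ is periodic along $g$, we obtain
\begin{equation}\label{eq:twosided}
p(\psi+kg)+p(\psi-kg)\ge p(\psi)\cosh(ak)\qquad(\psi\in G,\ k=1,\dots,u).
\end{equation}

For (i), integrate \eqref{eq:twosided} over $G\cap\{\lfloor\psi_o\rfloor=i\}$ and sum over $k$. The left side is at most $\sum_{1\le|k|\le u}\P(\lfloor\psi_o\rfloor=i+k)\le1$. Hence the probability in (i) is at most $1/u\le2\kappa$.

For (ii), integrate \eqref{eq:twosided} over $G$ with $k=u$ and use $\cosh x\ge|x|$. This gives $\E[|a|\1_G]\le2/u\le4\kappa$. By \eqref{eq:flat} and \eqref{eq:taylor}, the probability of failure at a point $\psi\in G$ is at most $1-\exp(-2|a|-\kappa^2)\le2|a|+\kappa^2$. A regular failure thus has probability at most $8\kappa+\kappa^2\le9\kappa$.

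In (iii), the two formulas for failures are immediate. For a success, disintegrate Lebesgue measure along the lines parallel to $g$. By the periodicity of $P$ and by \eqref{eq:flat}, the mass of successes on the line through $\psi$ is
$$\int_\R(\omega^\flat P)(\psi+tg)\,dt=\int_0^1P(\psi+tg)\sum_{k\in\Z}\omega^\flat\big(\psi+(t+k)g\big)\,dt=\bar P(\psi)\int_\R\omega^\flat(\psi+tg)\,dt .$$
The test spreads this mass along the line in proportion to $\omega^\flat$. The resulting density is $\omega^\flat\bar P$.
\end{proof}

\subsection{Removing the defects scale by scale}

All tests below use the parameter
$$\kappa=40\sqrt K/\ell=160\sqrt K/m .$$
We choose $m_0$ so that $9\kappa\le2^{-192}$ for $m\ge m_0$.

We construct sets $A_0\supset A_1\supset\dots\supset A_J$ of {\bf active} sites, starting from
$$A_0=\{\text{endpoints of bad edges}\}\cup\{o\}\cup(\Z^2\setminus\Lambda_n).$$

\begin{defi}
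An {\bf island} of level $j$ is a nonempty set $I\subset A_j\setminus\{o\}$ that has diameter at most $4L_j$ and lies at distance more than $L_{j+1}/4$ from $A_j\setminus I$. Its {\bf base} $z$ is its lexicographically first point, and its {\bf box} is $\Lambda_{R_j}(z)$.
\end{defi}

An island lies in its box, and the box contains no other point of $A_j$. Distinct islands of level $j$ are disjoint, and their boxes are at distance at least $L_{j+1}/4-2R_j\ge L_{j+1}/8$. The set $A_{j+1}$ will be obtained from $A_j$ by removing some islands. In particular, two adjacent active sites are always removed together. It follows that $\Z^2\setminus\Lambda_n$ stays active, and so does $o$.

Suppose that $A_0,\dots,A_j$ have been constructed. Give length $0$ to every edge contained in the box of some island of level less than $j$, and length $1$ to all other edges. Let $d_j$ be the resulting shortest-path pseudometric on $\Z^2$. The following lemma is proved in Appendix~\ref{app:metric}.

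\begin{lem}\label{lem:metric}
For all $x,y\in\Z^2$ we have $\frac12|x-y|-L_j\le d_j(x,y)\le2|x-y|$.
\end{lem}

For $z\in\Z^2$ and a power of two $\rho\ge8L_j$, define the cutoff
$$g^j_{z,\rho}(x)=\min\Big\{1,\ \big(2-d_j(z,x)/\rho\big)_+\Big\}.$$
It has the following properties.
\begin{enumerate}[(C1)]
\item It equals $1$ on $\Lambda_{4L_j}(z)$, it vanishes outside $\Lambda_{5\rho-1}(z)$, and its gradients are at most $1/\rho$ in absolute value.
\item It is constant on the box of every island of level less than $j$.
\item For fixed $j$ and $z$, the sets $E(g^j_{z,\rho})$ are disjoint for distinct $\rho$.
\end{enumerate}
Here (C1) follows from Lemma~\ref{lem:metric}, and (C2) from the definition of $d_j$. For (C3), note that the endpoints of an edge in $E(g^j_{z,\rho})$ are at $d_j$-distances $k$ and $k+1$ from $z$, with $\rho\le k<2\rho$.

Let $\cR_j$ be the set of powers of two in $[8L_j,R_j/8]$. Then $|\cR_j|\ge\frac14\log_2L_j-7\ge\frac18\log_2L_j$.

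\medskip\noindent{\bf The procedure.} For $j=0,\dots,J-1$, visit the islands of level $j$ in the lexicographic order of their bases. At an island $I$ with base $z$, apply to the current configuration the tests along $g^j_{z,\rho}$ for $\rho\in\cR_j$, in increasing order of $\rho$. At the first success, remove $I$ from the active set and move on to the next island. If all tests fail, $I$ stays active. The set of sites still active at the end of level $j$ is $A_{j+1}$.
\medskip

The {\bf history} at a given time consists of the boundary values, $(s_e)$, $B$, and the outcome of each test so far (success, regular failure or irregular failure). It determines the active set and the next test. Let $\cU$ be the union of the sets $E(g)$ over the tests performed so far.

\begin{defi}
A function $h:\Z^2\to\R$ is {\bf admissible} at a given time if it vanishes outside $\Lambda_n$, has zero gradient on $B\cup\cU$, is constant on each island removed so far, and takes integer values on the currently active sites.
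\end{defi}

\begin{lem}\label{lem:admissible}
When the procedure tests an island $I$ along $g$, the function $g$ is admissible. It equals $1$ on $I$ and $0$ on all other active sites.
\end{lem}

\begin{proof}
Let $j$ be the level of $I$. By (C1), $g=1$ on $I$, and both the support of $g$ and the edges of $E(g)$ lie in the box of $I$. Hence $g$ vanishes on $A_j\setminus I$, which contains $\Z^2\setminus\Lambda_n$. It also vanishes on all other boxes of level $j$, and by (C2) it is constant on all boxes of lower level. So $g$ is constant on each removed island, and it has zero gradient on the edges used for all islands visited before $I$. By (C3), it has zero gradient on the edges used earlier in the present visit.

It remains to consider a bad edge. Its endpoints lie both in $I$, both in $A_j\setminus I$, or both in one island removed at a lower level. In each case the gradient of $g$ on this edge is zero.
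\end{proof}

Two consequences will be used below. First, every test has $g_o=0$, so
\begin{equation}\label{eq:origin}
\lfloor\psi_o\rfloor=\varphi_o\quad\text{at all times.}
\end{equation}
Second, a test along $g$ changes gradients only on $E(g)$, so
\begin{equation}\label{eq:fresh}
y_e(\psi)=Y_e\quad\text{for all }e\in E_n\setminus\cU\text{ at all times.}
\end{equation}

The next lemma is the key step. It says that a removed island no longer restricts the shifts to integer values.

\begin{lem}\label{lem:invariance}
At every time, the conditional density of $\psi$ given the history has the form
\begin{equation}\label{eq:form}
Q(\psi)\prod_{e\in E_n\setminus\cU}b(y_e(\psi)),
\end{equation}
where $Q(\psi+h)=Q(\psi)$ for all $\psi$ and all admissible $h$. In particular, this density is adapted to every nonzero admissible function.
\end{lem}

\begin{proof}
The last assertion follows from the first. Indeed, if $g$ is admissible, then $E(g)\cap\cU=\emptyset$, and we may take $P=Q\prod_{e\notin\cU\cup E(g)}b(y_e)$.

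We prove the first assertion by induction. Initially it follows from \eqref{eq:density}, because an admissible function takes the same integer value at both ends of a bad edge. Suppose that it holds before an island $I$ is tested along $g$. By Lemma~\ref{lem:admissible} we may apply Lemma~\ref{lem:line}(iii). The factors $b(y_e)$ with $e\notin E(g)$ are constant along $g$. So \eqref{eq:form} holds after the test, with $\cU\cup E(g)$ in place of $\cU$ and with $Q$ replaced by a multiple of
$$\omega^\flat\bar Q,\qquad(\omega-\omega^\flat)\1_GQ\qquad\text{or}\qquad(\omega-\omega^\flat)\1_{G^c}Q,$$
where $\bar Q(\psi)=\int_0^1Q(\psi+tg)\,dt$.

Let $h$ be admissible after the test. It has zero gradient on $E(g)$, so the shift by $h$ preserves $\omega$, $\omega^\flat$ and $\1_G$. If the test failed, then $h$ was admissible before the test, and the shift preserves $Q$ as well.

If the test succeeded, then $h$ equals some real constant $\lambda$ on $I$. By Lemma~\ref{lem:admissible}, the function $h-\lambda g$ vanishes on $I$ and agrees with $h$ on the other active sites. It was therefore admissible before the test. Using this and then the periodicity of $Q$ along $g$, we get
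$$\bar Q(\psi+h)=\int_0^1Q\big(\psi+(t+\lambda)g\big)\,dt=\bar Q(\psi).$$
This completes the induction.
\end{proof}

\subsection{Obtaining sparsity from witnesses}

\begin{lem}\label{lem:sparse}
Let $0\le j\le J$ and suppose that $\Lambda_{L_j}(x)\subset\Lambda_n\setminus\{o\}$. Then $\P(x\in A_j)\le L_j^{-8}$.
\end{lem}

\begin{proof}
Besides the events $\cB(v)$, we use two further kinds of events.

Let $\cF(i,z)$ be the event that $z$ is the base of an island of level $i$ and that all its tests at that level are regular failures. By Lemmas~\ref{lem:invariance} and~\ref{lem:line}(ii), each test is a regular failure with conditional probability at most $9\kappa$ given the history. We have $(9\kappa)^{|\cR_i|}\le L_i^{-24}$, and the pairs $(i,z)$ are visited in a deterministic order. Successive conditioning therefore gives, for every set $T$ of pairs,
\begin{equation}\label{eq:Fbound}
\P\Big(\bigcap_{(i,z)\in T}\cF(i,z)\Big)\le\prod_{(i,z)\in T}L_i^{-24}.
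\end{equation}

Let $\cD(i,z)$ be the event that $(z,\rho)$ is not calm for some $\rho\in\cR_i$. It depends only on the variables $Y_e$ in $\Lambda_{R_i}(z)$, and by \eqref{eq:calm},
\begin{equation}\label{eq:Dbound}
\P(\cD(i,z))\le L_i^{-48}.
\end{equation}
Suppose that $(z,\rho)$ is calm. By (C1) and \eqref{eq:fresh}, at the test along $g^i_{z,\rho}$ the left side of \eqref{eq:regular} is at most $K/\ell^2=\kappa^2/1600$. So the configuration is regular at that test. Consequently, if an island of level $i$ with base $z$ is not removed, then $\cD(i,z)$ or $\cF(i,z)$ occurs.

We assign a location and a cost to each of these events:
$$\begin{array}{c|ccc}
\text{event}&\cB(v)&\cF(i,z)&\cD(i,z)\\\hline
\text{location}&\{v\}&\{z\}&\Lambda_{R_i}(z)\\
\text{cost}&L_0^{-8}&L_i^{-8}&L_i^{-16}
\end{array}$$
A {\bf witness} is a finite collection of such events in which the events of type $\cD$ have disjoint locations. Its cost is the product of the costs of its members, and it occurs if all its members occur. Its events of type $\cD$ are independent. So \eqref{eq:Bbound}, \eqref{eq:Fbound} and \eqref{eq:Dbound} give three upper bounds on the probability that it occurs, one for each type. Their geometric mean is the cost. Thus a witness occurs with probability at most its cost.

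For $j$ and $x$ as in the statement, we now construct a deterministic family $\cW_j(x)$ of witnesses with three properties:
\begin{itemize}
\item they are located in $\Lambda_{L_j}(x)$ and involve only levels $i<j$;
\item one of them occurs whenever $x\in A_j$;
\item their costs sum to at most $L_j^{-8}$.
\end{itemize}
This will prove the lemma. For $j=0$, take the single witness $\{\cB(x)\}$.

Now let $\Lambda_{L_{j+1}}(x)\subset\Lambda_n\setminus\{o\}$, and write $L=L_j$. Let $\cW_{j+1}(x)$ consist of:
\begin{enumerate}[(a)]
\item the unions of a member of $\cW_j(x)$ and a member of $\cW_j(y)$, where $2L<|x-y|\le L_{j+1}/2$;
\item the members of $\cW_j(x)$ with an event $\cF(j,z)$ added, where $|z-x|\le2L$;
\item the singletons $\{\cD(j,z)\}$, where $|z-x|\le2L$.
\end{enumerate}
All of these are located in $\Lambda_{L_{j+1}}(x)$. In (a) the two members are located in disjoint boxes, so their union is a witness and their costs multiply.

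Suppose that $x\in A_{j+1}$, so that also $x\in A_j$. If $A_j$ contains a point $y$ as in (a), then a witness of type (a) occurs. Otherwise $A_j\cap\Lambda_{2L}(x)$ is an island of level $j$, because $L_{j+1}/2-2L\ge L_{j+1}/4$. This island was not removed, so a witness of type (b) or (c) occurs. Finally, the costs sum to at most
$$(L_{j+1}+1)^2L^{-16}+2(4L+1)^2L^{-16}\le4L^{-13}+50L^{-14}\le L^{-12}=L_{j+1}^{-8}.$$
This completes the construction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Run the procedure to its end. Let $\cA$ be the event that $A_J\cap\Lambda_{n/2}\subset\Lambda_{L_J}$. It is determined by the final history. Lemma~\ref{lem:sparse} applies to every $x\in\Lambda_{n/2}\setminus\Lambda_{L_J}$, so
$$\P(\cA^c)\le(n+1)^2L_J^{-8}\le4n^{-2/3}.$$
Let $\cR$ be the set of powers of two in $[8L_J,n/10]$. Then $|\cR|\ge\frac14\log_2n$. Define
$$g=\frac1{|\cR|}\sum_{\rho\in\cR}g^J_{o,\rho}.$$
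By (C1) and (C2), $g$ equals $1$ on $\Lambda_{4L_J}$, vanishes outside $\Lambda_{n/2}$, and is constant on all boxes of level less than $J$. On $\cA$, it therefore takes the value $0$ or $1$ at every active site, and the same value at adjacent active sites. So on $\cA$ it is admissible, and by Lemma~\ref{lem:invariance} the conditional density of $\psi$ is adapted to it.

Suppose that $\cA$ occurs and that $(o,\rho)$ is calm for every $\rho\in\cR$. By (C1), (C3) and \eqref{eq:fresh}, the left side of \eqref{eq:regular} is then at most $K/(\ell^2|\cR|)$. Thus $\psi$ is $\kappa_*$-regular for $g$, where $\kappa_*=\kappa/\sqrt{|\cR|}$. By \eqref{eq:calm}, the probability that one of these pairs is not calm is at most $L_J^{-50}\le n^{-2/3}$. Apply Lemma~\ref{lem:line}(i) conditionally on the final history, and recall \eqref{eq:origin}. We obtain
$$\P(\varphi_o\in H)\le2\kappa_*|H|+5n^{-2/3},$$
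which is \eqref{eq:local}.

For the variance, put $t=1/(24\kappa_*)\ge1$. An interval of length $2t$ contains at most $3t$ integers, so it contains $\varphi_o$ with probability at most $1/4+5n^{-2/3}\le1/2$. Hence $\Var(\varphi_o)\ge t^2/2\ge c\,m^2\log n$.
\end{proof}

\section{Roughness for general weights}\label{sec:rough}

We now return to the torus and verify \eqref{eq:hyp}.

\subsection{Sparsity of exceptional gradients}

Fix an interval $I\subset\Z$ with $|I|\min_Iw^2\ge\Gamma(w)/2$. Let $N_0(w)$ be the least $N\ge2$ with $2^{4N^2}\ge|I|$.

\begin{lem}\label{lem:peierls}
Let $N\ge N_0(w)$ and let $\zeta:\Z\to[0,1]$ be even. Then for every $S\subset E(\T_N)$,
$$\E\prod_{e\in S}\zeta(\nabla_e\varphi)\le q^{|S|/2},\qquad\text{where}\quad q=\frac{32\,\|w\zeta\|^{1/2}\|w\|^{3/2}}{\Gamma(w)} .$$
\end{lem}

\begin{proof}
We may assume that $q\le1$. Put $\nu=4N^2$. The torus has $\nu$ vertices, $\nu$ plaquettes and $2\nu$ edges.

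We first bound $Z$ from below. Choose intervals $I_0\ni0$ and $I_1$, each with $\lceil|I|/2\rceil$ points, such that $I_1-I_0\subset I$. Consider the functions with values in $I_0$ on the parity class of the root and in $I_1$ on the other class. Since $w$ is even, they give
$$Z\ge\lceil|I|/2\rceil^{\nu-1}\big(\min_Iw\big)^{2\nu}\ge|I|^{-1}\big(\Gamma(w)/4\big)^\nu\ge\big(\Gamma(w)/8\big)^\nu .$$

Next, choose in each plaquette $P$ an edge that attains the maximum in $F_P$. Each edge is chosen at most twice and $\zeta\le1$, so
$$\prod_{\text{all }P}F_P\le\sum_{S':\,|S'|\ge\nu/2}\ \prod_{e\in S'}\zeta(\nabla_e\varphi).$$
There are at most $4^\nu$ sets $S'$. For each of them apply \eqref{eq:holder} with $f_e=w\zeta$ on $S'$ and $f_e=w$ elsewhere. Since $\|w\zeta\|\le\|w\|$, we get
$$\E\prod_{\text{all }P}F_P\le\frac{4^\nu\|w\zeta\|^{\nu/2}\|w\|^{3\nu/2}}Z\le q^\nu .$$

Finally, assign each horizontal edge of $S$ to the plaquette above it, and each vertical edge of $S$ to the plaquette on its right. The resulting set $\cP$ has at least $|S|/2$ elements, and $\prod_{e\in S}\zeta(\nabla_e\varphi)\le\prod_{P\in\cP}F_P$. The claim follows from \eqref{eq:chess}.
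\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Define $\zeta$ from $w$ as in \eqref{eq:zeta}. It is even and satisfies $w\zeta=w-w^{(m)}$. So in Lemma~\ref{lem:peierls} we have $q=32\,\theta_m(w)^{1/2}$. Choose $\delta_0$ so that $32\sqrt{\delta_0}=\delta_1^2$.

Root the surface at $y$, translate $x$ to $o$, and extend $\varphi$ periodically to $\Z^2$. Put $n=r-1$, so that $n\le N-1$. Both $\Lambda_n$ and $E_n$ project injectively to the torus. The image of $\Lambda_n$ contains neither $y$ nor the image of any point of $\partial\Lambda_n$. Hence $\varphi$ restricts to a surface in $\Lambda_n$ with weights $w_e=w$, and Lemma~\ref{lem:peierls} gives \eqref{eq:hyp}. With $r_0=n_0+1$, Proposition~\ref{prop:local} yields \eqref{eq:main}.
\end{proof}

\subsection{Checking the criterion}

In this subsection constants may depend on $W$ or $U$.

\begin{proof}[Proof of Corollary~\ref{cor:profile}]
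The profile is continuous and positive at some point, so it is bounded away from zero on some interval. Hence $\Gamma(w)\ge cM$ for large $M$. The envelope gives $\|w\|^2\le CM$.

For $0<\eta\le1$, let $O_\eta(t)$ be the oscillation of $W$ on $(t-3\eta,t+3\eta)$. Then $O_\eta(t)\le W^*((|t|-3)_+)$, and $O_\eta\to0$ almost everywhere as $\eta\to0$. By dominated convergence, $\int O_\eta^2\to0$. Let $M\ge1/\eta$ and $m=\lfloor\eta M\rfloor$. For every $t\in[k/M,(k+1)/M)$ we have $w(k)-w^{(m)}(k)\le O_\eta(t)$. Therefore
\begin{equation}\label{eq:osc}
\|w-w^{(m)}\|^2\le M\int_\R O_\eta^2,\qquad\text{and so}\qquad\theta_m(w)\le C\Big(\int_\R O_\eta^2\Big)^{1/2}.
\end{equation}
Fix $\eta$ so that the last quantity is at most $\delta_0$. For large $M$ we have $m\ge\max\{m_0,\eta M/2\}$, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:transition}(i)]
Let $\alpha=\lim U(k)/|k|^p$. Put $M=\beta^{-1/p}$, $W(t)=\exp(-\alpha|t|^p)$ and $\tilde w(k)=W(k/M)$. For each $\epsilon\in(0,1/4)$ there is $C_\epsilon$ such that
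$$\big|\beta U(k)-\alpha|k/M|^p\big|\le\epsilon\alpha|k/M|^p+C_\epsilon\beta\qquad\text{for all }k .$$
It follows that
$$|w(k)-\tilde w(k)|\le\gamma(\beta)\exp\big(-\alpha|k/M|^p/2\big),$$
where $\gamma(\beta)\to0$ as $\beta\to0$. For small $\beta$ we thus have $\Gamma(w)\ge cM$ and $\|w\|^2\le CM$. For $m\le M$ we also have
$$\|w-w^{(m)}\|\le\|\tilde w-\tilde w^{(m)}\|+C\gamma(\beta)\sqrt M .$$
Apply \eqref{eq:osc} to $\tilde w$ with $m=\lfloor\eta M\rfloor$. Choosing first $\eta$ and then $\beta$ small enough, we get $\theta_m(w)\le\delta_0$ and $m\ge\max\{m_0,\eta M/2\}$. The claim follows from Theorem~\ref{thm:main}.
\end{proof}

\section{Flatness in the low-temperature regime}\label{sec:flat}

\begin{proof}[Proof of Corollary~\ref{cor:transition}(ii)]
We may assume that $U(0)=0$. Take $\zeta(k)=\1_{k\ne0}$. By dominated convergence, $\|w\zeta\|\to0$ and $\|w\|\to1$ as $\beta\to\infty$. Since $1\le\Gamma(w)\le\|w\|^2$, we can take $I=\{0\}$ for large $\beta$. Lemma~\ref{lem:peierls} then holds for all $N\ge2$, and $q\to0$ as $\beta\to\infty$.

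Suppose that $\varphi_x\ne\varphi_y$. The edge boundary of $\{v:\varphi_v=\varphi_x\}$ separates $x$ from $y$, and $\varphi$ has nonzero gradient on all its edges. Its dual splits into simple circuits. Either one of these is non-contractible, and so has length at least $2N$, or one of them bounds a disc containing $x$ or $y$. In both cases there is such a circuit, of some length $k\ge4$, that passes within distance $k$ of $x$ or $y$. There are at most $Ck^23^k$ possible circuits of length $k$. Hence
$$\P(\varphi_x\ne\varphi_y)\le\sum_{k\ge4}Ck^23^kq^{k/2},$$
which tends to $0$ uniformly in $N$, $x$ and $y$.
\end{proof}

\appendix
\section{A geometric estimate}\label{app:metric}

\begin{proof}[Proof of Lemma~\ref{lem:metric}]
The upper bound holds because $d_j$ is at most the graph distance. For the lower bound, put $u_j=L_j^{-1/4}$ and $a_j=1-24\sum_{i<j}u_i$. Then $a_j\in[1/2,1]$. We show by induction that
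$$d_j(x,y)\ge a_j|x-y|-L_j .$$
This is clear for $j=0$. Assume it for $j$, and take a path from $x$ to $y$ of minimal $d_{j+1}$-length. Follow it until it first meets a box of level $j$. Replace the part between its first and last visits to that box by a path inside the box, and continue in the same way from the last visit. This does not increase the length.

The new path has pieces inside $k\ge0$ distinct boxes of level $j$, together with $k+1$ connecting pieces that use no edge of any such box. Let $s$ be the sum, over the connecting pieces, of the distances between their endpoints. Distinct boxes of level $j$ are at distance at least $L_{j+1}/8$, so $k\le1+8s/L_{j+1}$. Each box has diameter at most $2R_j=2u_jL_{j+1}$. Hence
$$|x-y|\le s+2kR_j\le(1+16u_j)s+2R_j .$$
On the connecting pieces, the $d_{j+1}$-length equals the $d_j$-length. The induction hypothesis gives
$$d_{j+1}(x,y)\ge a_js-(k+1)L_j\ge(a_j-8u_j)s-2L_j .$$
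Since $a_j-8u_j\ge a_{j+1}(1+16u_j)$, the last two displays imply
$$d_{j+1}(x,y)\ge a_{j+1}|x-y|-2R_j-2L_j\ge a_{j+1}|x-y|-L_{j+1}.$$
This completes the induction.
\end{proof}

\end{document}
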